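\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\tr}{tr}

\title{Cheeger constants and bounded volume classes\\of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a complete hyperbolic manifold of dimension $n\geq4$ with free fundamental group. Bowen proved that, when $n$ is even, the Cheeger constant of $M$ is bounded below by a positive number depending on $n$. We remove the parity assumption and obtain the bound $c\sqrt n$, with $c>0$ universal. Hence every discrete free group of isometries of $\Hy^n$, $n\geq4$, has critical exponent at most $n-1-\varepsilon$, with $\varepsilon>0$ independent of $n$. The proof rests on a formula that smooths cochains into differential forms. The same formula settles a conjecture of Kim and Kim on the vanishing of the bounded volume class for all pinched negatively curved manifolds. We also show that this conjecture fails without a lower curvature bound.
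\end{abstract}

\section{Introduction}
Integrating the volume form over straight simplices gives every oriented hyperbolic $n$-manifold $M$ a \emph{bounded volume class} in $H_b^n(M)$. Soma \cite{Soma} used these classes to produce many non-trivial elements in the third bounded cohomology of a free group. Their vanishing is closely tied to the \emph{Cheeger constant}
$$
h(M)=\inf_D\frac{\area(\partial D)}{\vol(D)},
$$
where $D$ ranges over the compact domains of $M$ with smooth boundary.

In dimensions $2$ and $3$ there are complete hyperbolic manifolds with free fundamental group and $h(M)=0$. It is natural to ask whether $h(M)$ can be zero, or arbitrarily small, in higher dimensions. For classical Schottky groups, Phillips and Sarnak \cite{PS} and Doyle \cite{Doyle} showed that the bottom of the spectrum $\lambda_0(M)$ stays away from zero. For arbitrary free groups, the best result we know of is due to Bowen \cite{Bowen}:

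\begin{thm}\label{bowen}
For every even $n\geq4$ there is $\varepsilon(n)>0$ such that $h(M)\geq\varepsilon(n)$ for every complete hyperbolic $n$-manifold $M$ with free fundamental group.
\end{thm}

Bowen's proof needs a non-zero $\ell^2$-Betti number for the uniform lattices of $\Isom(\Hy^n)$. There is none when $n$ is odd, and to our knowledge that case has remained open. We solve it, with a bound that is uniform in the dimension:

\begin{thmA}
For every $k\geq2$ there is $c_k>0$ with the following property. Let $M$ be a complete hyperbolic manifold of dimension $n\geq2k$. Suppose that $\pi_1(M)$ has cohomological dimension less than $k$, or more generally that it has a normal subgroup of cohomological dimension less than $k$ with amenable quotient. Then
$$h(M)\geq c_k\sqrt n.$$
\end{thmA}

We do not assume that $\pi_1(M)$ is finitely generated or residually finite. Writing $\delta(\Gamma)$ for the critical exponent, the case $k=2$ gives:

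\begin{cor}\label{gap}
There is a universal $\varepsilon>0$ with the following property. Let $n\geq4$ and let $\Gamma<\Isom(\Hy^n)$ be discrete. Suppose that $\Gamma$ is isomorphic to a free group, to the fundamental group of a closed hyperbolic surface, or to a subgroup of the fundamental group of a complete finite-volume hyperbolic $3$-manifold. Then
$$\lambda_0(\Gamma\backslash\Hy^n)\geq\varepsilon n\qquad\text{and}\qquad\delta(\Gamma)\leq n-1-\varepsilon.$$
If $\Gamma$ preserves the orientation, the bounded volume class of $\Gamma\backslash\Hy^n$ vanishes.
\end{cor}

When $\Gamma$ is non-elementary and geometrically finite, $\delta(\Gamma)$ is the Hausdorff dimension of its limit set \cite{Sul84}. The last assertion says that Soma's construction has no analogue in any degree $n\geq4$.

Our second result is about variable curvature. Let $M$ be a complete oriented manifold of dimension $n\geq3$ whose sectional curvature is bounded above by a negative constant, and consider the conditions:
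\begin{itemize}
\item[(i)] the bounded volume class of $M$ vanishes;
\item[(ii)] the volume form of $M$ has a bounded primitive;
\item[(iii)] $h(M)>0$.
\end{itemize}
Kim and Kim \cite{KK} proved that these are equivalent for pinched $3$-manifolds of infinite volume and positive injectivity radius, and conjectured that this description of (i) holds for all such $M$ of infinite volume. Hadziosmanovic \cite{Had} confirmed the conjecture for manifolds of bounded geometry, and proved that (iii) always implies (i). We settle the remaining direction:

\begin{thm}\label{kimkim}
(a) If the sectional curvature of $M$ is also bounded below, then (i), (ii) and (iii) are equivalent, whatever the injectivity radius.

(b) For every $n\geq3$ there is a complete oriented $n$-manifold of infinite volume and sectional curvature at most $-1/2$ that satisfies (i), but neither (ii) nor (iii).
\end{thm}

The idea behind Theorem \ref{kimkim}(a) comes from Marasco's proof \cite{Marasco} that the classes of exact $2$-forms annihilate the cup product in bounded cohomology; see \cite{FM,BF} for recent extensions of that theorem. Marasco averages a cochain against an equivariant partition of unity, following \cite{Frigerio}. He observes that the result has uniformly bounded differential, and can therefore be used in Stokes' Theorem on straight simplices. We apply this averaging to a \emph{primitive} of the cocycle obtained by integrating a closed form over straight simplices. It yields a primitive of the form with a pointwise estimate (Lemma \ref{primitive}). For bounded forms this gives Theorem \ref{kimkim}(a). For square-summable forms it shows that a certain pairing vanishes on every totally geodesic $\Hy^{2k}\subset\Hy^n$, and the Main Theorem follows by averaging over these subspaces.

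Three further ingredients are borrowed. The algebra in Lemma \ref{primitive} is that of the \v Cech--de Rham collating formula \cite[\S9]{BT}. Averaging over balls of the universal covering goes back to Gromov \cite{Gromov}; for locally symmetric spaces, bounded classes were turned into bounded forms by Burger and Iozzi \cite{BI}. Finally, the dimension count of Section 3.2 follows the methods of Cheeger and Gromov \cite{CG} and Gaboriau \cite{Gab}.

\section{Preliminaries}
\subsection{Straight simplices and bounded cohomology}
Manifolds are connected, differential forms are smooth, and balls $B(x,r)$ are closed. For a form $\omega$ we write $|\omega|(x)$ for the largest absolute value that $\omega$ takes on an orthonormal frame at $x$.

Let $M$ be a complete $n$-manifold of non-positive sectional curvature, and let $\Gamma=\pi_1(M)$ act on the universal covering $\tM$. The \emph{straight simplex} $[x_0,\dots,x_k]$ in $\tM$ is defined inductively as the geodesic cone with apex $x_0$ over $[x_1,\dots,x_k]$. It lies in every ball that contains its vertices. A $k$-form $\omega$ on $\tM$, invariant or not, defines the function
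$$
c_\omega(x_0,\dots,x_k)=\int_{[x_0,\dots,x_k]}\omega.
$$
If $\delta$ denotes the usual alternating sum over omitted variables, then $\delta c_\omega=c_{d\omega}$ by Stokes' Theorem. If $\omega$ is lifted from $M$, evaluating $c_\omega$ on the vertices of lifted simplices gives a singular cochain on $M$, for which we use the same symbol.

Suppose that the curvature is bounded above by a negative constant. Then for $k\geq2$ the volume of straight $k$-simplices is bounded by a constant $V_k$ \cite{IY}. So a bounded closed $k$-form $\omega$ on $M$ has a class $[c_\omega]$ in $H_b^k(M)$, the cohomology of the complex of bounded real singular cochains. The bounded volume class is the class of the volume form.

\subsection{Cheeger constants}
By the coarea formula, $h(M)$ is the largest constant such that
\begin{equation}\label{sobolev}
h(M)\int_M|f|\leq\int_M|df|
\end{equation}
for all smooth compactly supported $f\geq0$. The inequality extends to all compactly supported functions of bounded variation. We recall the standard effect of amenable coverings, in the spirit of \cite{Brooks}.

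\begin{lm}\label{amenable}
If $M_0\to M$ is a normal Riemannian covering with amenable deck group $Q$, then $h(M_0)\leq h(M)$.
\end{lm}
\begin{proof}
Let $f\geq0$ be smooth and compactly supported on $M$, with lift $f_0$. Choose a smooth compactly supported $\eta\geq0$ on $M_0$ whose $Q$-translates sum to $1$ near $\supp f_0$. For a finite set $\Phi\subset Q$ put $\eta_\Phi=\sum_{q\in\Phi}\eta\circ q^{-1}$. Then
$$
\int_{M_0}f_0\eta_\Phi=|\Phi|\int_Mf,\qquad
\int_{M_0}|d(f_0\eta_\Phi)|\leq|\Phi|\int_M|df|+\int_{M_0}f_0|d\eta_\Phi|.
$$
Let $F$ be the finite set of $q\in Q$ such that $q\supp\eta$ meets $\supp\eta$. The last integrand is bounded independently of $\Phi$. It vanishes outside the sets $q\supp\eta$ with $q\in\Phi$ and $qF\not\subset\Phi$. Along a F\o lner sequence the last integral is therefore $o(|\Phi|)$, and the claim follows from \eqref{sobolev}.
\end{proof}

\subsection{Smoothing cochains}
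In this section the curvature of $M$ is non-positive and bounded below. Choose a maximal $1$-separated subset of $M$ and let $Y\subset\tM$ be its preimage. The set $Y$ is locally finite, $\Gamma$ acts freely on it, and every point of $\tM$ is within distance $1$ of it.

Without a bound on the injectivity radius we cannot control the number of points of $Y$ in a ball. What we can control is the sum of the differentials of a partition of unity.

\begin{lm}\label{partition}
There is a smooth partition of unity $\{\rho_y\}_{y\in Y}$ on $\tM$ such that
$$
\rho_{\gamma y}(\gamma x)=\rho_y(x)\quad(\gamma\in\Gamma),\qquad
\supp\rho_y\subset B(y,2),\qquad
\sup_{x\in\tM}\sum_{y\in Y}|d\rho_y|(x)<\infty.
$$
\end{lm}
\begin{proof}
Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ that is $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$, and set
$$
\kappa(x,z)=\frac{\chi(d(x,z))}{\int_{\tM}\chi(d(x,z'))\,dz'}.
$$
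Then $\int\kappa(x,z)\,dz=1$ and
$$
\int_{\tM}|d_x\kappa(x,z)|\,dz\leq2\|\chi'\|_\infty\frac{\vol B(x,1)}{\vol B(x,1/2)}.
$$
The right-hand side is bounded, by the Bishop--Gromov inequality. Using a Borel fundamental domain, choose an equivariant Borel map $q\colon\tM\to Y$ with $d(z,q(z))\leq1$. The functions $\rho_y(x)=\int_{q^{-1}(y)}\kappa(x,z)\,dz$ have the required properties.
\end{proof}

Let $\alpha=(\alpha_{y_0\dots y_j})$ be a family of forms of a fixed degree on $\tM$, indexed by $Y^{j+1}$. Real-valued cochains are included as families of constant functions. We define the \emph{smoothing} of $\alpha$ as the locally finite sum
$$
\Theta(\alpha)=\sum_{y_0,\dots,y_j\in Y}\rho_{y_0}\,d\rho_{y_1}\wedge\dots\wedge d\rho_{y_j}\wedge\alpha_{y_0\dots y_j}.
$$
Since $\sum_y\rho_y=1$ and $\sum_yd\rho_y=0$, only the term omitting $y_0$ contributes to $\Theta(\delta\alpha)$. Hence
\begin{equation}\label{leibniz}
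d\,\Theta(\alpha)=\Theta(\delta\alpha)+(-1)^j\Theta(d\alpha).
\end{equation}
Moreover, by Lemma \ref{partition} there is a constant $C$, independent of $x$ and $\alpha$, such that
\begin{equation}\label{thetabound}
|\Theta(\alpha)|(x)\leq C\max\big\{|\alpha_{y_0\dots y_j}|(x)\;\big|\;y_0,\dots,y_j\in B(x,2)\big\}.
\end{equation}

The next lemma is the common tool of Sections 3 and 4.

\begin{lm}\label{primitive}
Let $\omega$ be a closed $k$-form on $\tM$, $k\geq1$, and let $\beta\colon Y^k\to\R$ satisfy $\delta\beta=c_\omega$ on $Y^{k+1}$. Then $\omega=d\varphi$ for a form $\varphi$ such that, for every $x\in\tM$,
$$
|\varphi|(x)\leq C\Big(\sup_{B(x,2)}|\omega|+\max_{y_0,\dots,y_{k-1}\in B(x,2)}|\beta(y_0,\dots,y_{k-1})|\Big).
$$
The constant $C$ does not depend on $\omega$, $\beta$ or $x$. If $\omega$ and $\beta$ are $\Gamma$-invariant, so is $\varphi$.
\end{lm}
\begin{proof}
Let $P_y$ be the homotopy operator of the geodesic contraction of $\tM$ onto $y$. Thus the integral of $P_y\alpha$ over a simplex is the integral of $\alpha$ over the cone with apex $y$ on that simplex, and $dP_y\alpha+P_yd\alpha=\alpha$ when $\alpha$ has positive degree. The maps in the contraction are $1$-Lipschitz, so
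\begin{equation}\label{conebound}
|P_y\alpha|(x)\leq d(x,y)\sup_{[y,x]}|\alpha|.
\end{equation}
For $0\leq j\leq k-1$ define the family of $(k-j-1)$-forms
$$
\omega^j_{y_0\dots y_j}=P_{y_j}\cdots P_{y_0}\omega,
$$
and let $\delta\omega^{-1}$ stand for the constant family $y_0\mapsto\omega$. We have $d\omega^0_{y_0}=\omega$, and for $j\geq1$
$$
d\omega^j_{y_0\dots y_j}=\omega^{j-1}_{y_0\dots y_{j-1}}-P_{y_j}d\omega^{j-1}_{y_0\dots y_{j-1}}.
$$
By induction, $d\omega^j=(-1)^j\delta\omega^{j-1}$. So \eqref{leibniz} becomes
$$
d\,\Theta(\omega^j)=\Theta(\delta\omega^j)+\Theta(\delta\omega^{j-1}).
$$
The last family consists of the functions $\omega^{k-1}_{y_0\dots y_{k-1}}(x)=c_\omega(y_0,\dots,y_{k-1},x)$. The identity $\delta c_\omega(y_0,\dots,y_k,x)=0$ therefore says that $\delta\omega^{k-1}=(-1)^kc_\omega$. Taking the alternating sum over $j$, we get
$$
d\sum_{j=0}^{k-1}(-1)^j\Theta(\omega^j)=\omega-\Theta(c_\omega).
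$$
On the other hand $d\,\Theta(\beta)=\Theta(c_\omega)$ by \eqref{leibniz}. Hence
$$
\varphi=\Theta(\beta)+\sum_{j=0}^{k-1}(-1)^j\Theta(\omega^j)
$$
is a primitive of $\omega$, and it depends equivariantly on $\omega$ and $\beta$. If $y_0,\dots,y_j$ lie in the convex set $B(x,2)$, then \eqref{conebound} gives $|\omega^j_{y_0\dots y_j}|(x)\leq4^{j+1}\sup_{B(x,2)}|\omega|$. The estimate now follows from \eqref{thetabound}.
\end{proof}

\subsection{Square-summable chains}
Fix $k\geq2$ and a closed oriented hyperbolic $2k$-manifold $N=\Lambda\backslash\Hy^{2k}$, which exists by \cite{Borel}. Choose a smooth triangulation of $N$, orient its simplices and lift it to $\Hy^{2k}$. Let $\Sigma_j$ be a finite set of representatives of the $\Lambda$-orbits of $j$-simplices. Let $F\subset\Lambda$ be a finite set containing the identity, such that the $(k-1)$-faces of the simplices of $\Sigma_k$ belong to $F\Sigma_{k-1}$. All these choices depend only on $k$.

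Let $C_j$ be the Hilbert space of square-summable simplicial $j$-chains of $\Hy^{2k}$. We identify it with the space of square-summable cochains, so that $\delta$ is the adjoint of the bounded operator $\partial$. Let $B_j\subset C_j$ be the closure of $\partial C_{j+1}$, which is the orthogonal complement of $\ker\delta$. Its von Neumann dimension is
$$
w_j=\sum_{\sigma\in\Sigma_j}\langle\Pi_{B_j}\sigma,\sigma\rangle,
$$
where $\Pi$ denotes orthogonal projection. The Hodge decomposition gives
\begin{equation}\label{hodge}
|\Sigma_k|=w_k+w_{k-1}+b,
\end{equation}
where $b$ is the $k$-th $\ell^2$-Betti number of $N$. Since $k$ is the middle dimension, $b>0$ by a theorem of Dodziuk \cite{Dod}; see also \cite[Chapter 1]{Luck}.

We will also use smooth Whitney forms \cite[Chapter IV]{Whitney}. They give a $\Lambda$-equivariant linear map $W$ from simplicial cochains to forms on $\Hy^{2k}$ such that $dW=W\delta$ and $\int_\sigma Wu=u(\sigma)$. The value of $Wu$ at a point depends only on the values of $u$ on simplices within a fixed distance of that point.

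\section{Proof of the Main Theorem}
Let $M=\Gamma\backslash\Hy^n$ with $n\geq2k$. By Lemma \ref{amenable} we may assume that $\Gamma$ itself has cohomological dimension less than $k$. We regard $\Hy^{2k}$ as a totally geodesic subspace of $\Hy^n$, and $\Lambda$ as a subgroup of $G=\Isom(\Hy^n)$. No relation between $\Lambda$ and $\Gamma$ is assumed.

\subsection{Cycles over a compact set}
\begin{lm}\label{vanishing}
Let $K\subset M$ be compact, let $\widetilde K\subset\Hy^n$ be its preimage and let $g\in G$. Suppose that $a\in C_k$ satisfies $\partial a=0$ and is supported on simplices $\sigma$ with $g\sigma\subset\widetilde K$. Then $a\in B_k$.
\end{lm}
\begin{proof}
After conjugating $\Gamma$ we may assume that $g$ is the identity. Let $u\in C_k$ satisfy $\delta u=0$. We have to show that $\langle u,a\rangle=0$. Let $\pi\colon\Hy^n\to\Hy^{2k}$ be the nearest point projection, which is smooth and $1$-Lipschitz, and consider the closed form $\omega=\pi^*Wu$.

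We first find a suitable primitive of $c_\omega$. The modules $L_j=\Z[Y^{j+1}]$ form a free $\Z\Gamma$-resolution of $\Z$. As $\Gamma$ has cohomological dimension at most $k-1$, the module $L_{k-1}/\partial L_k$ is projective. Hence $\partial L_k$ is a direct summand of $L_{k-1}$, and is projective as well. Composing the projection onto $\partial L_k$ with a section of $L_k\to\partial L_k$, we obtain a $\Gamma$-equivariant homomorphism
$$
s\colon L_{k-1}\to L_k\qquad\text{with}\qquad\partial s\partial=\partial.
$$
Set $\beta=c_\omega\circ s$. For $z\in L_k$ the chain $z-s\partial z$ is a cycle, hence a boundary, so $c_\omega$ vanishes on it. This means that $\delta\beta=c_\omega$.

The tuples $(y_0,\dots,y_{k-1})$ that lie in a ball $B(x,2)$ with $x\in\widetilde K$ fall into finitely many $\Gamma$-orbits. Since $s$ is equivariant, there is $R\geq2$ such that, for all such $x$ and all such tuples, the chain $s(y_0,\dots,y_{k-1})$ has $\ell^1$-norm at most $R$ and all its vertices in $B(x,R)$. Thus
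$$
|\beta(y_0,\dots,y_{k-1})|\leq RV_k\sup_{B(x,R)}|\omega|.
$$
Lemma \ref{primitive} now provides a primitive $\varphi$ of $\omega$ and a constant $C'$ such that
\begin{equation}\label{local}
|\varphi|(x)\leq C'\sup_{B(x,R)}|\omega|\leq C'\sup_{B(x,R)\cap\Hy^{2k}}|Wu|\qquad\text{for all }x\in\widetilde K\cap\Hy^{2k}.
\end{equation}

For a $(k-1)$-simplex $\tau$ of $\Hy^{2k}$, put $v(\tau)=\int_\tau\varphi$ if $\tau\subset\widetilde K$, and $v(\tau)=0$ otherwise. By \eqref{local}, $|v(\tau)|$ is at most a constant times the sum of $|u(\sigma)|$ over the simplices $\sigma$ within a fixed distance of $\tau$. The triangulation is cocompact, so $v$ is square-summable. For every $k$-simplex $\sigma\subset\widetilde K$, Stokes' Theorem gives $\delta v(\sigma)=\int_\sigma\omega=u(\sigma)$. Therefore
$$
\langle u,a\rangle=\langle\delta v,a\rangle=\langle v,\partial a\rangle=0.
$$
\end{proof}

The constants in this proof depend on $\Gamma$ and $K$, but they do not appear in the conclusion. This is what will make the final bound uniform.

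\subsection{Counting dimensions}
Let $\Omega=\Gamma\backslash G$. Fix $o\in\Hy^{2k}$ and let $p\colon\Omega\to M$ be the map $\Gamma g\mapsto\Gamma go$, which identifies $\Omega$ with the orthonormal frame bundle of $M$. Since $G$ is unimodular, $\Omega$ carries a measure $\mu$ invariant under the right action of $G$. We normalize it so that $p_*\mu$ is the Riemannian measure.

\begin{lm}\label{expansion}
For every compact $A\subset\Omega$ we have
$$b\cdot\mu(A)\leq|\Sigma_k|\cdot\mu(AF\setminus A).$$
\end{lm}
\begin{proof}
Call a measurable family of bounded operators $T_\xi\colon C_i\to C_j$, $\xi\in\Omega$, \emph{equivariant} if $T_{\xi\lambda}=\lambda^{-1}T_\xi\lambda$ for all $\lambda\in\Lambda$. For an equivariant family of positive operators on $C_j$ set
$$
\tr T=\sum_{\sigma\in\Sigma_j}\int_\Omega\langle T_\xi\sigma,\sigma\rangle\,d\mu(\xi)\in[0,\infty].
$$
For any equivariant family, the substitution $\xi\mapsto\xi\lambda$ gives
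\begin{align*}
\tr(T^*T)&=\sum_{\sigma\in\Sigma_i,\ \sigma'\in\Sigma_j,\ \lambda\in\Lambda}\int_\Omega\langle T_\xi\sigma,\lambda\sigma'\rangle^2\,d\mu\\
&=\sum_{\sigma\in\Sigma_i,\ \sigma'\in\Sigma_j,\ \lambda\in\Lambda}\int_\Omega\langle T_\xi\lambda^{-1}\sigma,\sigma'\rangle^2\,d\mu=\tr(TT^*).
\end{align*}
If $U=(U_\xi)$ is a family of closed subspaces whose projections form an equivariant family, we put $\Dim U=\tr\Pi_U$. This is additive on orthogonal sums.

For a compact $A'\subset\Omega$, let $E^j(A')_\xi\subset C_j$ be the closed span of the simplices $\lambda\sigma$ with $\sigma\in\Sigma_j$ and $\xi\lambda\in A'$. This family is equivariant. A simplex $\sigma\in\Sigma_j$ belongs to $E^j(A')_\xi$ when $\xi\in A'$, and is orthogonal to it otherwise. Hence $\Dim E^j(A')=|\Sigma_j|\,\mu(A')$. For the same reason, if $U_\xi\subset E^j(A')_\xi\cap B_j$ for all $\xi$, then
\begin{equation}\label{dimbound}
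\Dim U=\sum_{\sigma\in\Sigma_j}\int_{A'}\langle\Pi_{U_\xi}\sigma,\sigma\rangle\,d\mu\leq w_j\,\mu(A').
\end{equation}

Now let $Z_\xi$ be the kernel of the restriction of $\partial$ to $E^k(A)_\xi$, and let $I_\xi$ be the closure of its image. The partial isometries in the polar decompositions of the operators $\partial\,\Pi_{E^k(A)_\xi}$ are obtained by functional calculus, so they form a measurable equivariant family. They map the orthogonal complement of $Z_\xi$ in $E^k(A)_\xi$ onto $I_\xi$. The identity $\tr(T^*T)=\tr(TT^*)$ therefore gives
$$
|\Sigma_k|\,\mu(A)=\Dim Z+\Dim I.
$$

Write $\xi=\Gamma g$. If $\xi\lambda\in A$ and $\sigma\in\Sigma_k$, then the image of $g\lambda\sigma$ in $M$ lies within a fixed distance of the compact set $p(A)$. So Lemma \ref{vanishing} applies, and $Z_\xi\subset E^k(A)_\xi\cap B_k$. By the choice of $F$ we also have $I_\xi\subset E^{k-1}(AF)_\xi\cap B_{k-1}$. From \eqref{dimbound} we deduce
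$$
|\Sigma_k|\,\mu(A)\leq w_k\,\mu(A)+w_{k-1}\,\mu(AF).
$$
By \eqref{hodge} this reads $b\,\mu(A)\leq w_{k-1}\,\mu(AF\setminus A)$, and $w_{k-1}\leq|\Sigma_k|$.
\end{proof}

\subsection{Conclusion}
Let $D\subset M$ be a compact domain with smooth boundary and let $A=p^{-1}(D)$. For $\lambda\in F$ write $\lambda o=\exp_o(r_\lambda e_\lambda)$, where $e_\lambda$ is a unit vector and $r_\lambda\geq0$ does not depend on $n$ or $M$.

The map $\Gamma g\mapsto\Gamma\,dg(e_\lambda)$ sends $\mu$ to the Liouville measure of the unit tangent bundle $SM$, normalized so that each fibre has mass one. This measure is invariant under the geodesic flow. The average over $S^{n-1}$ of the absolute value of a coordinate is at most $1/\sqrt n$. So, for every smooth compactly supported $f$ on $M$,
$$
\int_\Omega|f(p(\xi\lambda))-f(p(\xi))|\,d\mu(\xi)\leq r_\lambda\int_{SM}|df(e)|\,de\leq\frac{r_\lambda}{\sqrt n}\int_M|df|.
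$$
Approximating the indicator function of $D$, we get $\mu(A\lambda\setminus A)\leq r_\lambda\area(\partial D)/\sqrt n$. Since $\mu(A)=\vol(D)$, Lemma \ref{expansion} yields
$$
b\cdot\vol(D)\leq\frac{|\Sigma_k|\sum_{\lambda\in F}r_\lambda}{\sqrt n}\,\area(\partial D).
$$
This proves the Main Theorem, with $c_k=b\big/\big(|\Sigma_k|\sum_{\lambda\in F}r_\lambda\big)$.\qed

\section{Bounded volume classes}
\subsection{Proof of Theorem \ref{kimkim}(a)}
Let $\omega$ be the volume form.

Assume (i), so that $c_\omega$ is the coboundary of a bounded singular cochain. Evaluating this cochain on the projections of straight simplices with vertices in $Y$ gives a bounded invariant $\beta\colon Y^n\to\R$ with $\delta\beta=c_\omega$. Lemma \ref{primitive} then gives a bounded invariant primitive of $\omega$ on $\tM$, which descends to $M$. This is (ii).

That (ii) implies (iii) is Stokes' Theorem.

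The implication from (iii) to (i) is known \cite{Had}, and we recall a proof. Let $z$ be a singular $n$-chain. As a current, its straightening is a compactly supported function $f$ whose total variation is the mass of its boundary. Since $n-1\geq2$, this mass is at most $V_{n-1}\|\partial z\|_1$. By \eqref{sobolev},
$$
|c_\omega(z)|=\Big|\int_Mf\Big|\leq\frac{V_{n-1}}{h(M)}\,\|\partial z\|_1.
$$
So $\partial z\mapsto c_\omega(z)$ is a well defined bounded functional on the space of boundaries. A Hahn--Banach extension of it is a bounded primitive of $c_\omega$.\qed

\subsection{Proof of Corollary \ref{gap}}
Each of the groups in the statement is torsion-free, and we check that it has a free normal subgroup with amenable quotient. For a surface group we take the commutator subgroup. The fundamental group of a finite-volume hyperbolic $3$-manifold has a normal subgroup of finite index that is an extension of $\Z$ by a free or surface group \cite{Agol,Wise}. The second derived subgroup of this subgroup is free and normal in the whole group, with virtually solvable quotient. Finally, the property passes to subgroups.

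The Main Theorem with $k=2$ thus gives $h(M)\geq c_2\sqrt n$ for $M=\Gamma\backslash\Hy^n$. Cheeger's inequality gives $\lambda_0(M)\geq c_2^2n/4$. By \cite{Sul87}, either $\delta(\Gamma)\leq(n-1)/2$ or $\lambda_0(M)=\delta(\Gamma)(n-1-\delta(\Gamma))$. In both cases $n-1-\delta(\Gamma)\geq\varepsilon$, where $\varepsilon=\min\{1,c_2^2/4\}$. The bounded volume class vanishes by Theorem \ref{kimkim}(a).\qed

\subsection{Proof of Theorem \ref{kimkim}(b)}
By \cite{Millson} there is a closed oriented hyperbolic $n$-manifold whose fundamental group surjects onto $\Z^2$. Let $(M,g)$ be the corresponding $\Z^2$-covering and let $\theta\colon M\to\R^2$ be a smooth equivariant map. The map $\theta$ is proper and its derivatives of every positive order are bounded. For $T\geq1$ set
$$
f=-\frac{3}{4n}\log\big(T^2+|\theta|^2\big)\leq0,\qquad g'=e^{2f}g.
$$
The volume forms are related by $\omega'=(T^2+|\theta|^2)^{-3/4}\om% 
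ega$. We show that $(M,g')$ is the required example. Unless marked otherwise, norms and integrals refer to $g$.

We have $|df|+|\Hess f|=O(1/T)$. For a $g$-orthonormal pair $e_1,e_2$, the sectional curvature $K'$ of $g'$ satisfies
$$
e^{2f}K'(e_1,e_2)=-1-|df|^2+\sum_{i=1}^2\big(df(e_i)^2-\Hess f(e_i,e_i)\big).
$$
We fix $T$ so large that
\begin{equation}\label{curv}
|df|\leq\tfrac14\qquad\text{and}\qquad K'\leq-\tfrac12e^{-2f}\leq-\tfrac12.
\end{equation}
At $g$-distance $r$ from a basepoint, $e^f$ is at least a constant times $(1+r)^{-3/(2n)}$. Hence $g'$ is complete.

With $\chi$ as in the proof of Lemma \ref{partition}, put $\psi_r=\chi(|\theta|/r)$. The set $\{|\theta|\leq r\}$ has $g$-volume comparable to $r^2$. So there are $c,C>0$ such that, for large $r$,
$$
\int_M\psi_r\,\omega'\geq c\,r^{1/2},\qquad
\int_M|d\psi_r|_{g'}\,\omega'=\int_M|d\psi_r|\,e^{(n-1)f}\leq C\,r^{-\frac12+\frac{3}{2n}}\leq C.
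$$
Thus $(M,g')$ has infinite volume and Cheeger constant zero. Condition (iii) fails, and by Stokes' Theorem so does (ii). To prove (i) we need two lemmas.

\begin{lm}\label{gprimitive}
The form $\omega'$ has a primitive that is bounded with respect to $g$.
\end{lm}
\begin{proof}
Subscripts $(i,j)\in\Z^2$ on $\eta$, $\nu$ and $\zeta$ will denote translates. Choose a smooth compactly supported $\eta\geq0$ with $\sum\eta_{ij}=1$, and let $\nu=\eta\omega/\int_M\eta$. Set $m_{ij}=\int_M\eta_{ij}\omega'$.

The forms $\eta_{ij}\omega'-m_{ij}\nu_{ij}$ have integral zero. Once translated back to $\supp\eta$, they are uniformly bounded together with their derivatives. By the Poincar\'e lemma with compact supports, they have uniformly bounded primitives $\alpha_{ij}$ supported in the corresponding translates of a fixed compact set.

Next choose a compactly supported $\zeta$ with $d\zeta=\nu-\nu_{1,0}$. Since $0\leq m_{ij}\leq C(1+|i|)^{-3/2}$ for some $C$, the sums $S_{ij}=\sum_{l\leq i}m_{lj}$ are uniformly bounded. Therefore $\alpha=\sum_{i,j}(\alpha_{ij}+S_{ij}\zeta_{ij})$ is bounded, and
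$$
d\alpha=\sum_{i,j}\big(\eta_{ij}\omega'-m_{ij}\nu_{ij}\big)+\sum_{i,j}(S_{ij}-S_{i-1,j})\,\nu_{ij}=\omega'.
$$
\end{proof}

\begin{lm}\label{gvolume}
For every $j\geq2$, the straight $j$-simplices of the metric $g'$ have uniformly bounded $g$-volume.
\end{lm}
\begin{proof}
A straight triangle with collinear vertices has no area. Any other one is a ruled surface with geodesic sides, immersed away from its apex. By the Gauss equation and \eqref{curv}, its curvature for $g'$ is at most $-\frac12e^{-2f}$. The area elements are related by $dA_g=e^{-2f}dA_{g'}$, so the Gauss--Bonnet formula bounds its $g$-area by $2\pi$.

For $j\geq3$ we estimate the effect of coning. Consider a $g'$-geodesic leaving the apex, with $g'$-arclength $t$ and $g$-arclength $s$, so that $dt=e^fds$. Let $J\neq0$ be a normal Jacobi field for $g'$ that vanishes at the apex, and let $y=|J|_{g'}$. The Jacobi equation and \eqref{curv} give $y_{tt}\geq\frac12e^{-2f}y$, that is, $y_{ss}-f_sy_s\geq y/2$. The function $w=y_s/y$ therefore satisfies
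$$
w_s\geq\tfrac12+f_sw-w^2.
$$
It tends to $+\infty$ at the apex, and $w_s>0$ wherever $w=1/2$. Hence $w\geq1/2$ everywhere, and $(\log|J|_g)_s=w-f_s\geq1/4$.

The two metrics have the same notion of orthogonality. So, when we move a $g$-distance $\ell$ towards the apex, all directions normal to the geodesic are contracted, for $g$, by a factor of at most $e^{-\ell/4}$. It follows that the $g$-volume of the cone over a $(j-1)$-simplex is at most $\int_0^\infty e^{-(j-1)\ell/4}\,d\ell=4/(j-1)$ times the $g$-volume of its base. The lemma follows by induction.
\end{proof}

Let $\alpha$ be the primitive given by Lemma \ref{gprimitive}, and define $c_\alpha$ and $c_{\omega'}$ using the straight simplices of $g'$. By Lemma \ref{gvolume} with $j=n-1$, the cochain $c_\alpha$ is bounded. Since $\delta c_\alpha=c_{\omega'}$, the bounded volume class of $(M,g')$ vanishes. This completes the proof of Theorem \ref{kimkim}.\qed

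\end{document}
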